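# The optimal rate and the full expansion in the Tracy–Widom limit for every β > 0

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every β > 0, the suitably centred k-th largest eigenvalue of the Gaussian β-ensemble converges to its Tracy–Widom law at the optimal rate $N^{-2/3}$. The error has a complete expansion in powers of this order, and each term is a combination of derivatives of the limit law with polynomial coefficients. The proof follows an idea of Bolin, Kirchner and Kovács: compute the weak error of a static problem from a backward Kolmogorov equation in an artificial time.

## 1. The problem and the result

Fix $\beta>0$ and an integer $k\ge1$, and put $\kappa=1/\beta$. The Gaussian β-ensemble is the law of $\lambda_1>\dots>\lambda_N$ with density proportional to
$$\prod_{i<j}|\lambda_i-\lambda_j|^\beta\exp\Big(-\frac\beta4\sum_i\lambda_i^2\Big).$$
Write $P_N(x)=\mathbb P(\lambda_k\le x)$. Apart from textbook facts, I use three published results.

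**(A) Dumitriu–Edelman [2].** Let $H_N$ be symmetric tridiagonal with independent entries: diagonal $a_i\sim\mathcal N(0,2/\beta)$ and off-diagonal $b_i\sim\chi_{\beta(N-i)}/\sqrt\beta$. Its eigenvalues form the Gaussian β-ensemble. The squared first coordinates of its unit eigenvectors are independent of the eigenvalues and have the Dirichlet$(\beta/2,\dots,\beta/2)$ law.

**(B) Ramírez–Rider–Virág [3].** The variable $N^{1/6}(\lambda_k-2\sqrt N)$ converges in law to minus the $k$-th lowest Dirichlet eigenvalue of $-\frac{d^2}{dx^2}+x+\frac2{\sqrt\beta}\dot W$ on $(0,\infty)$. Let $F$ be the limiting distribution function. For $k=1$ it is the Tracy–Widom(β) law.

**(C) Interior parabolic estimates [4, Ch. 3].** If a smooth $\phi$ solves $\phi_\tau+b\phi_\zeta+a\phi_{\zeta\zeta}=0$ on $[-1,1]^2$ with $a\ge a_0>0$, then $|\partial_\zeta^j\phi(0,0)|\le C\sup|\phi|$. The constant depends only on $j$, $a_0$, and bounds on $a,b$ and finitely many of their derivatives.

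As Edelman and Sutton observed, $H_N$ is a finite-difference approximation of the white-noise operator in (B), with mesh $N^{-1/3}$. The problem is to determine its weak error.

### Best previous results

This account is from memory, since I could not search the literature.

- For β = 1, 2, Johnstone and Ma [5] proved the rate $N^{-2/3}$ for $\lambda_1$, following El Karoui's work on complex Wishart matrices. Choup [6] found the first correction for β = 2.
- Bornemann [7] proved an expansion in powers of $N^{-2/3}$ for β = 2. He computed its first several terms and found them to be combinations of derivatives of $F$ with rational polynomial coefficients. His corresponding expansions for β = 1, 4 rest on hypotheses. I know of no proof of this "linear form" at all orders for any β.
- For even integers β, Forrester and Trinh [8] found the centring that gives the rate $N^{-2/3}$ for the one-point density.
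- For general β, (B) gives no rate. The best quantitative result I know is Lambert and Paquette's coupling of the characteristic polynomial to its edge limit, with error $N^{-1/6+\varepsilon}$ [9].

### New results

Set
$$\nu=\nu_N=N+\tfrac12-\tfrac1\beta,\qquad G_N(s)=P_N\big(2\sqrt\nu+\nu^{-1/6}s\big),\qquad\langle s\rangle=1+|s|.$$
Write $g_N=O_{\mathcal S}(\delta_N)$ if $\sup_s\langle s\rangle^q|g_N^{(l)}(s)|=O(\delta_N)$ as $N\to\infty$, for all integers $l,q\ge0$. Constants may depend on β and $k$.

**Theorem 1.** There are operators $D_j=\sum_{i=1}^{2j}p_{ji}(s,\kappa)\,\partial_s^i$, with $p_{ji}\in\mathbb Q[s,\kappa]$ independent of $k$, such that the following holds. For every $\beta>0$, $k\ge1$ and $m\ge0$, the function $F'$ is Schwartz and
$$G_N=F+\sum_{j=1}^m\nu^{-2j/3}D_jF+O_{\mathcal S}\big(N^{-2(m+1)/3}\big).$$
The first correction is
$$D_1F=\frac{s^2}{20}F'-\frac{3}{20\beta}F''.$$

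**Corollary 2.** The Kolmogorov and total variation distances between $G_N$ and $F$ are $O(N^{-2/3})$. No centring and scaling does better:
$$\liminf_{N\to\infty}N^{2/3}\inf_{\mu\in\mathbb R,\ \sigma>0}\ \sup_s|P_N(\mu+\sigma s)-F(s)|>0.$$

To my knowledge, three things are new: the optimal rate for general β, the unconditional expansion for every β ≠ 2, and the linear form at all orders, even for β = 2. Laguerre and Jacobi ensembles are not treated.

### The idea taken from the source

Bolin, Kirchner and Kovács [1] give a static problem an artificial time. The backward Kolmogorov equation and Itô's formula then express the weak error as the expected time integral of a defect.

Their estimates need Gaussian variables and a $C^2$ functional, so they do not apply here. Their strategy does apply if **the spectral level $x$ is used as time**. Section 2 finds the backward equation, and Section 3 shows that it supplies the missing smoothness. Section 4 uses Itô's formula to compute the weak error between sizes $N-1$ and $N$. Sections 5 and 6 analyse and sum these errors.

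Using a rank-one perturbation as the space variable is due to Bloemendal and Virág [10], who found the $N=\infty$ version of equation (1). Related "quantum Painlevé" equations appear in work of Nagoya and of Rumanov.

## 2. An exact backward equation

For $N>k$, let $J=H_N+ye_1e_1^{\mathsf T}$ and $U(x,y)=\mathbb P(\lambda_k(J)\le x)$. This function is nonincreasing in $y$.

**Proposition 3.** The function $U$ is smooth on $\mathbb R^2$ and satisfies
$$U_x+(N-xy+y^2)U_y+2\kappa yU_{yy}=0.\tag{1}$$
Moreover $U(x,0)=P_N(x)$, and $U(x,y)\to P_{N-1}(x)$ uniformly in $x$ as $y\to-\infty$.

For $y\ge0$, this is the backward equation of the diffusion $dY=(N-xY+Y^2)\,dx+2\sqrt{\kappa Y}\,dW_x$.

*Proof.* Put $\theta=\beta/2$, $a=J_{11}$, $\xi=a-y$ and $c_i=b_i^2$. In the coordinates $(J_{ii},c_i)$, the density of $J$ is a constant times
$$e^{-\theta\xi^2/2}\prod_{i\ge2}e^{-\theta J_{ii}^2/2}\prod_{i<N}c_i^{\theta(N-i)-1}e^{-\theta c_i}.$$
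Write $[g]=\mathbb E[g\,\mathbf 1_{\lambda_k(J)\le x}]$. Translating the diagonal by $x$ moves all dependence on $(x,y)$ into the Gaussian factors. Hence $U$ is smooth, and
$$U_x=-\theta[\operatorname{tr}J-y],\qquad U_y=\theta[\xi],\qquad U_{yy}=\theta^2[\xi^2]-\theta U.\tag{2}$$

First take $y=0$ and condition on the eigenvalues. By (A), the spectral weights can be written $\pi_i=\gamma_i/\Gamma$, where the $\gamma_i$ are independent Gamma$(\theta)$ variables. Their sum $\Gamma$ has mean $N\theta$ and is independent of $\pi$. We have
$$a=\sum_i\pi_i\lambda_i,\qquad c_1=\sum_i\pi_i\lambda_i^2-a^2,\qquad \gamma_i\partial_{\gamma_i}a=\pi_i(\lambda_i-a).$$
For smooth $g$, integration by parts gives $\mathbb E[\gamma_i\partial_{\gamma_i}g(a)]=\mathbb E[(\gamma_i-\theta)g(a)]$. Multiplying by $\lambda_i$ and summing yields
$$\mathbb E[c_1g'(a)\mid\lambda]=\theta\,\mathbb E[(Na-\operatorname{tr}J)g(a)\mid\lambda].$$
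Choose $g(a)=e^{\theta ya-\theta y^2/2}$, the likelihood ratio of parameter $y$ to parameter $0$. Integrating over $\{\lambda_k\le x\}$ gives, for every $y$,
$$[\operatorname{tr}J]=N[a]-y[c_1].\tag{3}$$

Next, for $r>0$ the substitution $(x-a,c_1)\mapsto(r(x-a),rc_1)$ is a congruence of $xI-J$. By Sylvester's law of inertia it preserves the event $\{\lambda_k\le x\}$. Make this substitution in the integral for $U$ and differentiate at $r=1$:
$$\big[1+\theta(N-1)-\theta c_1+\theta\xi(x-y-\xi)\big]=0.$$
By (2), this says
$$\theta[c_1]=\theta(N-1)U+(x-y)U_y-\theta^{-1}U_{yy}.$$
By (2) and (3), $U_x=-NU_y-\theta(N-1)yU+\theta y[c_1]$. These two identities give (1).

Finally, delete the first row and column of $J$ to obtain $H'$, which has the law of $H_{N-1}$. As $y\to-\infty$, the first entry of $xI-J$ tends to $+\infty$. Its Schur complement tends to $xI-H'$, which is almost surely nonsingular. Thus $U(x,y)\to P_{N-1}(x)$. The convergence is uniform because these are distribution functions with a continuous limit. ∎

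### Edge coordinates

From now on $N$ is large. Put $n=N-\kappa$, $h=n^{-1/3}\le\frac14$ and $v_\pm=v\pm h/2$, and define
$$x=2\sqrt n+n^{-1/6}t,\qquad y=\sqrt n\,\frac{v_-}{v_+},\qquad u(t,v)=U(x,y).$$
The function $u$ is smooth for $v>-h/2$ and extends continuously to $v=-h/2$.

Let $X_\pm=v_\pm^2\partial_v$ and $Z=v_+v_-\partial_v$. Then $\sqrt n\,\partial_y=X_+/h$, $y\partial_y=Z/h$ and $y^2\partial_y/\sqrt n=X_-/h$. Also
$$X_++X_--2Z=h^2\partial_v,\qquad ZX_\pm=X_\pm(Z\mp h).\tag{4}$$
Equation (1) becomes $M_hu=0$, where
$$M_h=\partial_t+\partial_v-tZ+\kappa(2Z+h)X_+=\partial_t+B\partial_v+A\partial_v^2,\tag{5}$$
$$A=2\kappa v_-v_+^3,\qquad B=1-tv_+v_-+\kappa v_+^2(4v_-+h).$$

Set $f_N^\pm(t)=u(t,\pm h/2)$. Since $\nu_N=n+\frac12$ and $\nu_{N-1}=n-\frac12$, Proposition 3 gives
$$f_N^+=G_N\circ\sigma_h,\qquad f_N^-=G_{N-1}\circ\sigma_{-h},\tag{6}$$
where
$$\sigma_h(t)=\big(1+\tfrac{h^3}2\big)^{1/6}t+\frac2{h^2}\Big(\big(1+\tfrac{h^3}2\big)^{1/6}-\big(1+\tfrac{h^3}2\big)^{2/3}\Big).$$
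As a power series in $h$,
$$\sigma_h(t)=t-\frac h2+\frac{h^3t}{12}+\frac{h^4}{48}\pmod{h^6}.\tag{7}$$

## 3. Regularity, uniformly in N

**Lemma 4.** For every $q$, uniformly in large $N$ and $0\le v_-\le\frac12$, we have $u\le C_q\langle t\rangle^{-q}$ for $t\le0$ and $1-u\le C_q\langle t\rangle^{-q}$ for $t\ge0$.

*Proof. Left tail.* Here $y\ge0$, so $u\le P_N(x)$. We use test vectors, as Ledoux and Rider do in [11].

Let $L=\lfloor N^{1/3}\rfloor$. For $0\le j<k$, let $\psi_j$ have entries $\sqrt{2/L}\sin(\pi i/L)$ at positions $jL+i$, $1\le i<L$, and zeros elsewhere. These unit vectors have disjoint, nonadjacent supports. The min–max principle gives $\lambda_k\ge\min_jR_j$, where $R_j=\psi_j^{\mathsf T}H_N\psi_j$.

For $i\le kL$ we have $\mathbb Eb_i=\sqrt N+O(N^{-1/6})$. Therefore
$$\mathbb ER_j=2\sqrt N\cos(\pi/L)+O(N^{-1/6})=2\sqrt n+O(N^{-1/6}).$$
The variable $R_j-\mathbb ER_j$ is a combination of $O(L)$ independent centred entries with coefficients $O(1/L)$. These centred entries have uniformly bounded moments of each order. By the Marcinkiewicz–Zygmund inequality, $\|R_j-\mathbb ER_j\|_q=O(N^{-1/6})$. Markov's inequality gives the claim.

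*Right tail.* Use $w=1/v_+$, so that $y=\sqrt n(1-hw)$. On $0\le w\le1/h$ the operator is
$$M_h=\partial_t+\big(t(1-hw)-w^2-\kappa h\big)\partial_w+2\kappa(1-hw)\partial_w^2.$$
We compute
$$M_he^{-w\sqrt t}=e^{-w\sqrt t}\Big(-\frac w{2\sqrt t}+\sqrt t\,(w^2+\kappa h)-(1-hw)\,t\,(\sqrt t-2\kappa)\Big).$$
For $t\ge t_0(\beta)$, this is negative when $w\le1$ and less than $e^{-\sqrt t/2}$ when $w\ge1$. Hence
$$\phi=1-U-e^{-w\sqrt t}-\int_t^\infty e^{-\sqrt r/2}\,dr$$
satisfies $M_h\phi>0$ on $[t_0,\infty)\times[0,1/h]$.

We have $\phi<0$ at $w=0$, and $\limsup_{t\to\infty}\sup_w\phi\le0$. So a positive supremum would be attained at a point with $w>0$, where $\phi_t\le0$. If $w<1/h$, then $\phi_w=0$ and $\phi_{ww}\le0$ there. If $w=1/h$, then $\phi_w\ge0$, the drift is negative, and the diffusion coefficient vanishes. Both cases give $M_h\phi\le0$, a contradiction.

Thus $\phi\le0$. The claim follows because $v_-\le\frac12$ implies $w\ge1$. ∎

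Call a sequence $(g_N)$ *regular* if it is uniformly bounded and $g_N'=O_{\mathcal S}(1)$.

**Lemma 5.** The sequences $f_N^+$, $G_N$ and $f_N^-$ are regular.

*Proof.* By (6) it suffices to treat $f_N^+$. In this proof use $z=v_-$, so that
$$A=2\kappa z(z+h)^3,\qquad B=1-tz(z+h)+\kappa(4z+h)(z+h)^2.$$
Fix $t_*\in\mathbb R$ and an integer $j_0$. Let $\bar u=u$ if $t_*\le0$, and $\bar u=1-u$ otherwise. Let $\omega$ be the supremum of $\bar u$ over $|t-t_*|\le1$, $0\le z\le\frac12$. By Lemma 4, $\omega\le C_q\langle t_*\rangle^{-q}$ for every $q$.

For a small constant $c\le\frac15$, depending only on $j_0$ and β, put
$$r=c/\langle t_*\rangle,\qquad R=[t_*,t_*+r]\times[0,r],\qquad d=t_*+r-t+4z.$$
On $R$ we have $0\le d\le5r\le1$ and $B\ge\frac34$.

*Step 1: away from $z=0$.* Let $(t_1,z_1)\in R$ with $z_1>0$. Put $\alpha=z_1(z_1+h)^3$, so $z_1^4\le\alpha\le z_1/8$. Under $t=t_1+\alpha\tau$, $z=z_1+\alpha\zeta$, the equation becomes
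$$\bar u_\tau+B\bar u_\zeta+\alpha^{-1}A\bar u_{\zeta\zeta}=0.$$
On $[-1,1]^2$ the coefficient $\alpha^{-1}A$ is uniformly bounded below. Both coefficients have uniformly bounded derivatives of each order, since $\langle t_*\rangle z_1\le1$. By (C),
$$|\partial_z^j\bar u(t_1,z_1)|\le C_j\,\omega\,z_1^{-4j}.\tag{8}$$

*Step 2: up to $z=0$.* We show by induction on $j\le j_0$ that
$$\mu_j:=\max_R\,d^{4j}|\partial_z^j\bar u|\le C\omega.\tag{9}$$
The case $j=0$ is clear. For $j\ge1$, let $g=\partial_z^j\bar u$ and $\mathcal L=\partial_t+(B+jA_z)\partial_z+A\partial_z^2$. Differentiating the equation $j$ times gives
$$|\mathcal Lg|\le C'\langle t_*\rangle\sum_{i=1}^j|\partial_z^i\bar u|,$$
where $C'$ depends only on $j_0$ and β. Since $\langle t_*\rangle\le5c/d$, choosing $5cC'\le1$ yields
$$|\mathcal Lg|\le d^{-4j-1}\sum_{i=1}^j\mu_i.$$
Also $A_z\ge0$ and $A/d\le\kappa(z+h)^3/2$. So, for $c$ and $h$ small in terms of $j_0$ and β,
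$$\mathcal L\,d^{-4j}=4j\,d^{-4j-1}\Big(1-4(B+jA_z)+16(4j+1)\frac Ad\Big)\le-4j\,d^{-4j-1}.$$

Suppose $\mu_j>0$, and take a point where it is attained. If $t=t_*+r$ or $z=r$ there, then $d\le5z$, and (8) gives (9).

Otherwise, for one choice of sign, $\phi=\pm g-\mu_jd^{-4j}$ attains its maximum $0$ at that point. There $\phi_t\le0$, $\phi_z\le0$ and $A\phi_{zz}\le0$, using $A=0$ when $z=0$. Hence $\mathcal L\phi\le0$, which gives $4j\mu_j\le\sum_{i=1}^j\mu_i$. The induction hypothesis now gives (9).

*Step 3: conclusion.* At $(t_*,0)$ we have $d=r$. So for $1\le j\le j_0$, the derivative $\partial_z^ju$ there is at most $C\omega\langle t_*\rangle^{4j}$ in absolute value. This decays faster than every power of $\langle t_*\rangle$. By the equation, $\partial_t^lu$ is a combination of $\partial_zu,\dots,\partial_z^{2l}u$ with coefficients polynomial in $t,z,h$. Since $j_0$ was arbitrary, the lemma follows. ∎

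By (B), Lemma 5 and the Arzelà–Ascoli theorem, $F$ is smooth, $F'$ is Schwartz, and $G_N\to F$ locally uniformly with all derivatives.

## 4. The weak error of one step

Let $\mathbb D$ be the ring of differential operators in $t$ with coefficients in $\mathbb Q[\kappa,t]$, and write $\partial=\partial_t$. The formal series
$$Y=1+\sum_{m\ge1}h^mY_m,\qquad Y_m\in\mathbb D,\quad Y_m1=0,$$
form a group $\mathbb G$. Let $Y^{[M]}$ denote truncation after $h^M$. For regular sequences, write $g_N\sim Yf_N$ if
$$g_N=Y^{[M]}f_N+O_{\mathcal S}(h^{M+1})\quad\text{for every }M.$$
Each $Y_m$ sends regular sequences to $O_{\mathcal S}(1)$ and preserves $O_{\mathcal S}$ bounds. Hence these relations can be composed and inverted.

In this section use $z=v_+$, so that
$$A=2\kappa z^3(z-h),\qquad B=1-tz(z-h)+\kappa z^2(4z-3h).$$
Comparing powers of $z$ shows that $M_h\hat u=0$ has exactly one formal power series solution with $\hat u|_{z=0}=f$. It is $\hat u=\sum_jz^jK_jf$, where $K_0=1$, $K_{-1}=K_{-2}=0$, and
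$$(j+1)K_{j+1}=-(\partial+jht)K_j+(j-1)\big(t+(2j-1)\kappa h\big)K_{j-1}-2\kappa(j-1)(j-2)K_{j-2}.\tag{10}$$
Its value at $z=h$ is $S_hf$, where $S_h=\sum_jh^jK_j\in\mathbb G$.

**Proposition 6.** $f_N^+\sim S_hf_N^-$.

*Proof.* Fix $L\ge1$, and put $\tilde u=\sum_{j\le L}z^jK_jf_N^-$ and $e=u-\tilde u$. By (10), $M_h\tilde u$ contains only the powers $z^j$ with $j\ge L$. Lemma 5 therefore gives, on $\mathbb R\times[0,h]$,
$$|M_h\tilde u|\le Ch^L,\qquad |e|\le C,\qquad e|_{z=0}=0.$$

Let $|t_*|\le1/h$. On $[t_*-1,t_*]\times[0,h]$, for large $N$, we have $B\ge\frac12$ and $-2\kappa h^4\le A\le0$. Extend $A$ and $B$ to all real $z$ by their endpoint values. They are then bounded and continuous, so there is a weak solution of
$$dz_\tau=-B(t_*-\tau,z_\tau)\,d\tau+\sqrt{2|A(z_\tau)|}\,dW_\tau,\qquad z_0=h,\quad0\le\tau\le1.$$
It never exceeds $h$, because for $z\ge h$ the noise vanishes and the drift is negative.

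Let $\tau_0$ be its hitting time of $0$, and let $\rho=\min(\tau_0,1)$. The process $(t_*-\tau,z_\tau)$ has generator $-M_h$. Apply Itô's formula to $e$, stopping also when $z_\tau=\delta$, and let $\delta\downarrow0$. Since $M_hu=0$ and $e$ is continuous, we obtain the weak error formula
$$e(t_*,h)=\mathbb E\,e(t_*-\rho,z_\rho)-\mathbb E\int_0^\rho(M_h\tilde u)(t_*-\tau,z_\tau)\,d\tau.$$

The integral is $O(h^L)$. The variable in the first expectation vanishes unless $\tau_0>1$. On that event, the martingale part of $z_1$ is at least $\frac12-h\ge\frac14$. Its quadratic variation is at most $4\kappa h^4$, so the event has probability at most $\exp(-1/(128\kappa h^4))$. Thus $e(t_*,h)=O(h^L)$ uniformly for $|t_*|\le1/h$.

Write $e_N=e(\cdot,h)$. Lemma 5 gives $e_N=O_{\mathcal S}(1)$, since $f_N^+-f_N^-$ vanishes at $\pm\infty$. In particular $e_N=O(h^L)$ also for $|t|>1/h$. Now use the Landau–Kolmogorov inequality and an elementary weighted bound:
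$$\|e_N^{(l)}\|_\infty^2\le C\|e_N\|_\infty\|e_N^{(2l)}\|_\infty,\qquad
\|\langle t\rangle^qe_N^{(l)}\|_\infty^2\le\|e_N^{(l)}\|_\infty\|\langle t\rangle^{2q}e_N^{(l)}\|_\infty.$$
They give $e_N=O_{\mathcal S}(h^{L/4})$. Take $L=4M+4$. Since $\tilde u(\cdot,h)=S_h^{[M]}f_N^-+O_{\mathcal S}(h^{M+1})$, the claim follows. ∎

Let $\Sigma_h=\sum_l\frac1{l!}(\sigma_h(t)-t)^l\partial^l\in\mathbb G$. Taylor's formula gives $g_N\circ\sigma_{\pm h}\sim\Sigma_{\pm h}g_N$ for regular $g_N$. With (6) and Proposition 6, we obtain
$$G_N\sim T_hG_{N-1},\qquad T_h:=\Sigma_h^{-1}S_h\Sigma_{-h}\in\mathbb G.\tag{11}$$

## 5. The structure of the one-step operator

This section is purely algebraic, and κ is treated as an indeterminate.

**Lemma 7.**

1. $T_h=1+h^5\big(\frac\kappa{10}\partial^2-\frac{t^2}{30}\partial\big)\pmod{h^6}$.
2. $T_{-h}=T_h^{-1}$.
3. For $m\ge5$, the coefficient of $h^m$ in $T_h$ has order at most $m-3$.

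*Proof of 1.* Recursion (10) gives
$$\begin{aligned}
K_1&=-\partial,\qquad K_2=\tfrac12\partial^2+\tfrac h2t\partial,\\
K_3&=-\tfrac16\partial^3-\tfrac13t\partial-h\big(\tfrac12t\partial^2+(\tfrac16+\kappa)\partial\big)-\tfrac{h^2}3t^2\partial,\\
K_4&=\tfrac1{24}\partial^4+\tfrac13t\partial^2+(\tfrac1{12}+\kappa)\partial+h\big(\tfrac14t\partial^3+(\tfrac16+\tfrac32\kappa)\partial^2+\tfrac12t^2\partial\big)\pmod{h^2},\\
K_5&=-\tfrac1{120}\partial^5-\tfrac16t\partial^3-(\tfrac1{12}+\tfrac75\kappa)\partial^2-\tfrac15t^2\partial\pmod h.
\end{aligned}$$
Hence, modulo $h^6$,
$$S_h=e^{-h\partial}+\tfrac{h^3}6t\partial-h^4\big(\tfrac16t\partial^2+\tfrac1{12}\partial\big)+h^5\big(\tfrac1{12}t\partial^3+(\tfrac1{12}+\tfrac\kappa{10})\partial^2-\tfrac1{30}t^2\partial\big).$$
Equivalently, with $\eta(t)=t-h+\frac{h^3t}6-\frac{h^4}{12}$,
$$S_hf=f\circ\eta+h^5\big(\tfrac\kappa{10}f''-\tfrac{t^2}{30}f'\big)\pmod{h^6}.$$
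By (7), $\sigma_{-h}\circ\eta=\sigma_h$ modulo $h^6$. This proves part 1.

*Proof of 2.* Work in $\mathbb Q[\kappa,t][[v,h]]$. By (4) and (5),
$$h^2M_h=h^2(\partial_t-tZ)-2Z+X_-+X_+\big(1+\kappa h^2(2Z-h)\big).$$
Replacing $h$ by $-h$ fixes $Z$ and exchanges $X_+$ with $X_-$.

There is a series $g\in\mathbb Q[\kappa,\zeta][[h]]$ with
$$g(0)=1,\qquad g(\zeta+h)=\big(1+\kappa h^2(2\zeta+h)\big)g(\zeta).$$
To construct it, write $g=\exp\sum_{m\ge1}h^m\ell_m(\zeta)$ and take logarithms. The coefficient of $h^{m+1}$ determines the polynomial $\ell_m'$ from the earlier ones, and we set $\ell_m(0)=0$.

By (4), $g(Z)X_\pm=X_\pm g(Z\mp h)$. Consequently
$$g(Z)X_-=X_-\big(1+\kappa h^2(2Z+h)\big)g(Z),\qquad g(Z)X_+\big(1+\kappa h^2(2Z-h)\big)=X_+g(Z).$$
Thus $g(Z)M_h=M_{-h}\,g(Z)$.

Given a polynomial $f$, let $\hat u$ be the formal solution of $M_h\hat u=0$ with value $f$ at $v=-h/2$. Its value at $v=h/2$ is $S_hf$. The series $g(Z)\hat u$ is annihilated by $M_{-h}$. It has the same two values, because $g(0)=1$ and the coefficient of $Z$ vanishes at $v=\pm h/2$.

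For solutions of the equation with $-h$, the operator $S_{-h}$ maps the value at $h/2$ to the value at $-h/2$. So $S_{-h}S_hf=f$. Elements of $\mathbb D$ are determined by their action on polynomials. Hence $S_{-h}=S_h^{-1}$, and part 2 follows from (11).

*Proof of 3.* Say that $\sum h^mY_m$ has weight at least $w$ if $\operatorname{ord}Y_m\le m-w$ for all $m$, where negative order means zero. These lower bounds add under multiplication. The series $\Sigma_{\pm h}$ and their inverses have weight at least $0$.

Multiplying (10) by $h^{j+1}$ shows that $h^jK_j$ is a noncommutative polynomial in $h\partial$, $h^2t$ and $\kappa h^3$. Therefore $T_h-T_h|_{\kappa=0}$ has weight at least $3$.

At $\kappa=0$, the operator $M_h$ is a derivation, so products of formal solutions are solutions. Then $S_h$, and hence $T_h$, is multiplicative on polynomials. It follows that
$$T_h|_{\kappa=0}=\sum_l\frac{\delta^l}{l!}\partial^l,\qquad \delta=(T_ht-t)|_{\kappa=0}.$$
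By part 1, $h^5$ divides $\delta$. So $T_h|_{\kappa=0}-1$ has weight at least $4$, and $T_h-1$ has weight at least $3$. ∎

## 6. Summing the errors

**Proof of Theorem 1.** Put $\varepsilon_\pm=h(1\pm h^3/2)^{-1/3}$, so that $\varepsilon_+=\nu_N^{-1/3}$ and $\varepsilon_-=\nu_{N-1}^{-1/3}$. We first find a formal series $\mathcal D(\varepsilon)=\sum_{j\ge0}\varepsilon^jQ_j$, with $Q_0=1$ and $Q_j\in\mathbb D$, such that
$$\mathcal D(\varepsilon_+)=T_h\,\mathcal D(\varepsilon_-).\tag{12}$$

Rewrite this as
$$\mathcal D(\varepsilon_+)-\mathcal D(\varepsilon_-)=(T_h-1)\mathcal D(\varepsilon_-),\qquad T_h-1=\sum_{l\ge5}h^lT^{(l)}.$$
Both sides vanish through order $h^3$, and $\varepsilon_+^j-\varepsilon_-^j=-\frac j3h^{j+3}+\cdots$. So the coefficient of $h^{j+3}$ expresses $Q_j$ as a rational combination of

- the operators $Q_i$ with $1\le i<j$, and
- the operators $T^{(l)}Q_i$ with $l\ge5$ and $l+i\le j+3$.

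Thus (12) has a unique solution. By induction and Lemma 7(3), for $j\ge1$ the operator $Q_j$ annihilates constants and has order at most $j$.

The substitution $h\mapsto-h$ sends $\varepsilon_\pm$ to $-\varepsilon_\mp$. By Lemma 7(2), $\mathcal D(-\varepsilon)$ also solves (12). Uniqueness forces $Q_j=0$ for odd $j$. Define $D_j=Q_{2j}$, renaming the variable $s$. The coefficient of $h^5$ gives $-\frac23Q_2=T^{(5)}$, so
$$D_1=\frac{s^2}{20}\partial-\frac{3\kappa}{20}\partial^2.$$

It remains to prove the error bound. Let $\mathcal R=\mathcal D^{-1}$ and $M=2m+4$, and set
$$V_N=\mathcal R^{[M]}(\nu_N^{-1/3})\,G_N.$$
By (12), $\mathcal R(\varepsilon_+)T_h=\mathcal R(\varepsilon_-)$. Together with (11) and Lemma 5, this gives
$$V_N-V_{N-1}=O_{\mathcal S}(N^{-(M+1)/3}).$$
Also $V_N\to F$ pointwise with all derivatives. Summing the increments from $N+1$ to infinity gives
$$V_N=F+O_{\mathcal S}(N^{-(M-2)/3}).$$
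Apply $\mathcal D^{[M]}(\nu^{-1/3})$ to both sides and use Lemma 5 once more:
$$G_N=\mathcal D^{[M]}(\nu^{-1/3})F+O_{\mathcal S}(N^{-2(m+1)/3}).$$
The terms $\nu^{-2j/3}D_jF$ with $j>m$ are absorbed by the remainder. ∎

**Proof of Corollary 2.** The upper bounds follow from Theorem 1 with $m=0$. For total variation, take $l=1$ and $q=2$ in the definition of $O_{\mathcal S}$.

Suppose the lower bound fails. Along a subsequence there are then $\alpha_N>-1$ and $\gamma_N$ with
$$\sup_s|G_N(s+\alpha_Ns+\gamma_N)-F(s)|=o(N^{-2/3}).$$
By convergence of types, $\alpha_N,\gamma_N\to0$. Put $\delta_N=|\alpha_N|+|\gamma_N|+\nu^{-2/3}$. For each $s$, Theorem 1 gives
$$(\alpha_Ns+\gamma_N)F'(s)+\nu^{-2/3}D_1F(s)=o(\delta_N).$$
Divide by $\delta_N$ and pass to a further subsequence. We obtain
$$(\alpha s+\gamma)F'+\varrho\,D_1F=0\qquad\text{with }(\alpha,\gamma,\varrho)\ne0.$$
If $\varrho=0$, then $F'\equiv0$. If $\varrho\ne0$, solving this first-order equation for $F'$ gives
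$$F'(s)=C\exp\big(\beta s^3/9+c_2s^2+c_1s\big).$$
Neither function is a probability density on $\mathbb R$, a contradiction. ∎
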